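# Splitting weak tangents of limit sets in higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K\subset\mathbb{RP}^d$ be a closed set invariant under a Zariski dense subgroup of $\mathrm{SL}_{d+1}(\mathbb R)$, such as its limit set, and let $k=\lfloor\dim_{\mathrm A}K\rfloor$. We prove that some weak tangent of $K$ contains
$$\mathbb R^k\times B,\qquad B\subset\mathbb R,\qquad \dim_{\mathrm H}B=\dim_{\mathrm A}K-k .$$
Consequently $K$ has Nagata dimension $k$, and it is minimal for conformal Assouad dimension whenever $k\ge1$. The group need not be Anosov, discrete or finitely generated. We obtain corresponding results for self-affine sets in every dimension, without separation or domination. The proof adapts the alignment and amplification argument of Anttila and Rutar to sets which need not contain copies of themselves at every location and scale.

## 1. Introduction

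Conformal dimension, which goes back to Pansu [Pa], records how far the dimension of a metric space can be lowered by a quasisymmetric map. Limit sets of discrete groups are among the motivating examples, and in rank one the loss can be drastic. A quasi-Fuchsian limit set is quasisymmetric to a circle, and a Schottky limit set to the middle-thirds Cantor set, however large their dimensions are.

A group of higher rank acts on projective space by maps which are far from conformal. Much is now known about the Hausdorff dimension of the resulting limit sets [GMT, PSW, LPX], and about their affine relatives, the self-affine sets [BHR, LPZ]. For conformal dimension, the known results concern affine maps. Mackay [Ma] treated self-affine carpets, and further planar classes were handled in [KOR, BKR]. Anttila and Rutar [AR, §5.3] showed that the Assouad dimension of a weakly dominated, irreducible, planar self-affine set cannot be lowered once it is at least $1$. In higher dimensions, weak tangents with a product structure are known for diagonal sponges [FH].

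This leaves the following problem. *Can a quasisymmetry lower the Assouad dimension of the limit set of a Zariski dense subgroup of $\mathrm{SL}_{d+1}(\mathbb R)$, $d\geq 2$, when that dimension is at least $1$?* To our knowledge this was open even for Anosov subgroups of $\mathrm{SL}_3(\mathbb R)$. So was its analogue for irreducible self-affine sets in $\mathbb R^3$.

We show that the answer is always no. Two features of the planar argument are missing in this setting. A general limit set need not contain a copy of itself near each point at each scale. Moreover, in dimension three and higher the maps act non-conformally on the slices.

### 1.1. Weak tangents and conformal dimension

The *Assouad dimension* $\dim_{\mathrm A}K$ is the infimum of those $s$ for which every ball of radius $R$ in $K$ can be covered by $C_s(R/r)^s$ balls of radius $r<R$. Let $K\subset\mathbb R^D$ be compact. A *weak tangent* of $K$ at $x$ is a limit, in the local Hausdorff sense, of sets $(K-x_n)/r_n$ with $K\ni x_n\to x$ and $r_n\to0$. For subsets of $\mathbb{RP}^d$ we use the preimage in the unit sphere, which has the same local geometry.

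**Proposition 1.1** ([Fu], [KOR, Proposition 5.7]). *The largest Hausdorff dimension of a weak tangent of a non-empty compact set $K$ is $\dim_{\mathrm A}K$.*

The *conformal Assouad dimension* $\mathcal C\dim_{\mathrm A}K$ is the infimum of the Assouad dimensions of the quasisymmetric images of $K$; see [MT]. The set is *minimal* if this equals $\dim_{\mathrm A}K$.

The *Nagata dimension* $\dim_{\mathrm N}K$ is the least integer $n$ for which there is a constant $c$ with the following property. For each $r>0$, $K$ has a cover by sets of diameter at most $cr$ such that no set of diameter at most $r$ meets more than $n+1$ of them.

### 1.2. Main results

**Theorem A.** *Let $\Gamma$ be a Zariski dense subsemigroup of $\mathrm{SL}_{d+1}(\mathbb R)$. Let $K\subset\mathbb{RP}^d$ be non-empty and closed, with $\gamma K\subset K$ for all $\gamma\in\Gamma$. Put $s=\dim_{\mathrm A}K$ and $k=\lfloor s\rfloor$. Then some weak tangent of $K$ contains an isometric copy of $\mathbb R^k\times B$, where $B\subset\mathbb R$ is compact and $\dim_{\mathrm H}B=s-k$.*

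**Corollary B.** *In the setting of Theorem A, $\dim_{\mathrm N}K=\lfloor s\rfloor$ and*
$$\mathcal C\dim_{\mathrm A}K=\begin{cases}s,&s\ge1,\\0,&s<1.\end{cases}\tag{1.1}$$

A semigroup $\Sigma$ of invertible matrices is *strongly irreducible* if it preserves no finite union of proper non-zero subspaces. It is *proximal* if the closure of $\mathbb R\Sigma$ contains a matrix of rank one.

**Theorem C.** *Let $K\subset\mathbb R^d$ be non-empty and compact, and put $s=\dim_{\mathrm A}K$. Suppose that a semigroup of invertible affine maps sends $K$ into itself, and let $\Sigma$ be the semigroup of linear parts.*

1. *If $\Sigma$ is strongly irreducible and proximal, then (1.1) holds.*
2. *If $\wedge^i\Sigma$ is strongly irreducible and proximal for all $1\le i<d$, then the conclusions of Theorem A and Corollary B hold. Moreover, every linear map $\pi$ on $\mathbb R^d$ satisfies*
$$\dim_{\mathrm A}\pi(K)\ge\min\{\operatorname{rank}\pi,\ s\}.$$

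Some remarks are in order.

1. Since $\dim_{\mathrm A}\ge\dim_{\mathrm H}$, lower bounds for Hausdorff dimension become lower bounds for conformal Assouad dimension. For example, embed a cocompact Fuchsian group in the upper left block of $\mathrm{SL}_3(\mathbb R)$. By [LPX], its small Zariski dense deformations have limit curves of Hausdorff dimension close to $3/2$. These curves are therefore minimal and, unlike quasi-Fuchsian limit curves, are not quasicircles.
2. For (1.1) we only need $\wedge^2\Gamma$ to be strongly irreducible and proximal. Proximality cannot be dropped, as is shown by Schottky subgroups of $\mathrm{SO}(3,1)$ whose limit sets have dimension greater than $1$.
3. Theorem C covers self-affine sets with arbitrary overlaps. Its last assertion allows no exceptional directions. Compare [Or, Wu] for general planar sets, and [BKK] for the Hausdorff dimension of projections onto lines under a separation condition.
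4. Both theorems follow from Theorem 4.1, which concerns arbitrary $C^1$ maps.

We do not compute $\dim_{\mathrm A}K$ itself, and our method says nothing about the following.

**Question 1.2.** Let $K$ be the limit set of a Zariski dense Anosov subgroup of $\mathrm{SL}_{d+1}(\mathbb R)$, with $d\geq2$ and $\dim_{\mathrm H}K>1$. Is $K$ minimal for conformal Hausdorff dimension?

### 1.3. Outline of paper

Section 2 introduces Furstenberg's galleries and proves two amplification lemmas. Section 3 extracts the one property of matrix semigroups that we need. The main argument is in Section 4, and the results above are deduced in Section 5.

The guiding idea comes from [AR, §4.2]. There, a copy of a thick piece of a projection is attached to each point of a large slice. The copies are aligned by pigeonholing, the resulting loss is recovered by amplification, and an eccentric map turns the configuration into a product.

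We use this scheme twice. In §4.2 it is run with entropy, and alignment becomes near independence. We then tilt the projection and apply Hochman's inverse theorem [Ho], following the perturbation idea of Wu [Wu]; see also [BHR]. The averaging over scales is in the spirit of [Fu, HS]. In §4.3 we apply the eccentric map *before* choosing the slice, so that its action on the slice no longer matters.

### 1.4. Notation

Logarithms are in base $2$, and $H$ denotes Shannon entropy. Dyadic cubes are half-open, and a cube of *level* $i$ has side $2^{-i}$. The symbol $\lfloor\cdot\rfloor$ is applied coordinatewise. Constants in $O(\cdot)$ and $\gtrsim$ depend only on the ambient dimension unless we say otherwise.

## 2. Galleries and amplification

### 2.1. Amplifying dimension

The following is a variant of a definition from [Fu]. A family $\mathcal H$ of subsets of $\mathbb R^p$ is a *gallery* if it has two properties:

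- it is invariant under similarities;
- if $E_i\in\mathcal H$ and $\operatorname{dist}(y,E_i)\to0$ for every $y\in E$, then $E\in\mathcal H$.

Let $M_N(\mathcal H)$ be the largest number of level $N$ cubes in $[0,1)^p$ which a member of $\mathcal H$ can meet. Then $M_{N+N'}\le M_NM_{N'}$, so we may define
$$\dim\mathcal H=\lim_{N\to\infty}\frac{\log M_N(\mathcal H)}N=\inf_N\frac{\log M_N(\mathcal H)}N .$$

**Lemma 2.1** (Furstenberg). *A gallery of dimension $t\ge0$ contains a compact set whose Hausdorff and box dimensions both equal $t$.*

*Proof.* Every bounded member has upper box dimension at most $t$, so we may assume that $t>0$. Fix $0<t'<t$. For each $n$, take a finite member $E\subset[0,1)^p$ with one point in each of $M_n\ge2^{nt}$ cubes of level $n$. Choose a cube $Q$, of level $0\le i\le n$, which maximises $2^{it'}\#(E\cap Q)$.

Comparison with $[0,1)^p$ gives $2^{nt'}2^{p(n-i)}\ge2^{nt}$, so $n-i\to\infty$. Rescale the uniform probability measure on $E\cap Q$ to the unit cube. Comparison with subcubes of $Q$ shows that it gives mass at most $2^{-at'}$ to each cube of level $a\le n-i$.

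Take weak limits as $n\to\infty$ and then as $t'\to t$. We obtain a probability measure with $\mu(B(y,r))=O(r^t)$. Its support belongs to the gallery and has Hausdorff dimension at least $t$. ∎

For a gallery $\mathcal H$ in $\mathbb R^p$, put
$$\mathcal H'=\{B\subset\mathbb R^{p-1}:\mathbb R\times B\in\mathcal H\}.$$
This is a gallery, and $\dim\mathcal H'\le\dim\mathcal H-1$. The next lemma turns approximate products into exact ones.

**Lemma 2.2.** *Let $u\ge0$. Suppose that for each $m$ there are a set $E_m\in\mathcal H$, an interval $I_m$ of length $1/2$ and a non-empty set $B_m\subset[0,1)^{p-1}$ such that:*

- *$B_m$ meets at least $2^{m(u-o(1))}$ cubes of level $m$;*
- *every point of $I_m\times B_m$ is within distance $2^{1-m}$ of $E_m$.*

*Then $\dim\mathcal H'\ge u$.*

*Proof.* Fix $N$. Let $R_m$ be the largest number of level $i+N$ cubes which $B_m$ meets inside a single cube of level $i$, where $\sqrt m\le i\le m-\sqrt m-N$. Then $B_m$ meets at most $2^{O(\sqrt m+N)}R_m^{m/N}$ cubes of level $m$. Hence $\liminf_m R_m\ge2^{Nu}$.

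Take a cube which attains $R_m$, and magnify by $2^i$ about this cube and the midpoint of $I_m$. The interval now has length $2^{i-1}\to\infty$, and the error is $2^{i+1-m}\to0$. The magnified part of $B_m$ contains a $2^{-N}$-separated subset of $[0,1]^{p-1}$ with $\gtr\!\!\!\!\!\phantom{.}\gtrsim2^{Nu}$ points. A subsequential limit $B$ of these subsets satisfies $\mathbb R\times B\in\mathcal H$. Thus $M_N(\mathcal H')\gtrsim2^{Nu}$ for every $N$. ∎

### 2.2. Galleries of weak tangents

Let $M\subset\mathbb R^D$ be a smooth submanifold of dimension $d$, and let $K\subset M$ be non-empty and compact. Say that $E\subset T_xM$ *occurs at* $x\in K$ if there are $z_n\to x$ in $\mathbb R^D$ and $r_n\to0$ such that
$$\operatorname{dist}(z_n+r_ny,K)=o(r_n)\qquad\text{for each }y\in E .$$
Equivalently, a translate of $E$ lies in a weak tangent at $x$.

Suppose that $E_i$ occurs at $x_i$, that $x_i\to x$, and that $\operatorname{dist}(y,E_i)\to0$ for all $y\in E$. A diagonal argument shows that $E$ occurs at $x$.

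For $0\le j\le d$, let $\mathcal H_j$ consist of those $B\subset\mathbb R^{d-j}$ for which $O(\mathbb R^j\times B)$ occurs at $x$, for some $x\in K$ and some linear isometry $O\colon\mathbb R^d\to T_xM$. The pairs $(x,O)$ form a compact set, so $\mathcal H_j$ is a gallery. By the definition and Proposition 1.1,
$$\mathcal H_{j+1}=\mathcal H_j',\qquad\dim\mathcal H_0=\dim_{\mathrm A}K.\tag{2.1}$$

Let $f$ be a $C^1$ diffeomorphism of $M$ with $f(K)\subset K$. If $p_n,p_n'\in K$ tend to $x$, then
$$f(p_n)-f(p_n')=Df(x)(p_n-p_n')+o(|p_n-p_n'|),$$
where $Df(x)$ is extended linearly to $\mathbb R^D$. Therefore
$$E\text{ occurs at }x\quad\Longrightarrow\quad Df(x)E\text{ occurs at }f(x).\tag{2.2}$$
This is the only way in which the invariance of $K$ is used.

## 3. Limit covectors in matrix semigroups

Let $Y$ be a finite-dimensional space. A non-empty set $L\subset Y^*\setminus\{0\}$ is *locally spanning* if every neighbourhood of every point of $L$ contains a basis of $Y^*$ made of elements of $L$.

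Given a family of norms on $Y$, call $\ell\in Y^*\setminus\{0\}$ a *limit covector* if there are norms $|\cdot|_i$ in the family and constants $c_i>0$ with $c_i|y|_i\to|\ell(y)|$ for all $y\in Y$.

**Lemma 3.1.** *Let $\Sigma$ be a strongly irreducible and proximal semigroup acting on a Euclidean space $X$, and let $Y\subset X$ be a non-zero subspace. Then the limit covectors of the norms $y\mapsto|\sigma y|$ on $Y$, for $\sigma\in\Sigma$, contain a locally spanning set.*

*Proof.* Let $\Omega$ be the set of non-zero $\omega\in X^*$ such that, for some unit vector $u$, the map $y\mapsto\omega(y)u$ lies in the closure of $\mathbb R\Sigma$. By proximality, $\Omega$ is non-empty. It is invariant under non-zero scalars and under $\omega\mapsto\omega\circ\sigma$.

The set $\Omega$ is not contained in a finite union of proper subspaces. Otherwise the smallest such union would be preserved by the dual action, contradicting strong irreducibility.

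Let $\omega\in\Omega$, with $c_i\sigma_i\to\omega(\cdot)u$. By the previous paragraph, $\Omega$ contains a basis $\omega_1,\dots,\omega_r$ of $X^*$ with $\omega_a(u)=1$ for all $a$. For each $i$, the covectors $c_i\,\omega_a\circ\sigma_i$ form a basis contained in $\Omega$, and they all tend to $\omega$ as $i\to\infty$. So $\Omega$ is locally spanning.

The non-zero restrictions of elements of $\Omega$ to $Y$ therefore form a locally spanning set, and they are limit covectors. ∎

Return to the setting of §2.2, and let $\Gamma$ be a family of $C^1$ diffeomorphisms of $M$ which send $K$ into itself. Given $x\in K$ and a subspace $W\subset T_xM$, each $f\in\Gamma$ defines a norm on the orthogonal complement $W^\perp\subset T_xM$ by
$$|y|_f=\operatorname{dist}\bigl(Df(x)y,\ Df(x)W\bigr).\tag{3.1}$$

**Definition 3.2.** Let $0\le j<d$. The family $\Gamma$ is *$j$-twisting* if, for all $x\in K$ and all $W$ of dimension $j$, the limit covectors of the norms (3.1) contain a locally spanning set.

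**Proposition 3.3.**

1. *A semigroup of affine maps of $\mathbb R^d$ with linear parts $\Sigma$ is $j$-twisting if $\wedge^{j+1}\Sigma$ is strongly irreducible and proximal.*
2. *A semigroup $\Gamma\subset\mathrm{SL}_{d+1}(\mathbb R)$, acting on the sphere by $x\mapsto\gamma x/|\gamma x|$, is $j$-twisting if $\wedge^{j+2}\Gamma$ is strongly irreducible and proximal.*

*Proof.* Let $w$ be the wedge product of a basis of $W$. In case (1), if $f$ has linear part $A$, then
$$|y|_f=\frac{|A(w\wedge y)|}{|Aw|}.$$
In case (2), put $v=x\wedge w$. The derivative at $x$ is $\gamma/|\gamma x|$ followed by the orthogonal projection onto $(\gamma x)^\perp$, so
$$|y|_f=\frac{|\gamma(v\wedge y)|}{|\gamma v|\,|\gamma x|}.$$
The denominators do not depend on $y$. The maps $y\mapsto w\wedge y$ and $y\mapsto v\wedge y$ are injective on $W^\perp$. Now apply Lemma 3.1 to their images. ∎

Both conditions hold trivially for $j=d-1$, since the exterior power is then one-dimensional.

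## 4. Splitting weak tangents

The goal of this section is the following theorem.

**Theorem 4.1.** *Let $M$, $K$ and $\Gamma$ be as in Section 3. Put $s=\dim_{\mathrm A}K$, and let $0\le k\le s$ be an integer. Suppose that $\Gamma$ is $j$-twisting for all $0\le j<k$. Then a weak tangent of $K$ contains an isometric copy of $\mathbb R^k\times B$, where $B\subset\mathbb R^{d-k}$ is compact and $\dim_{\mathrm H}B=s-k$.*

*If in addition $k=\lfloor s\rfloor<d$ and $\Gamma$ is $k$-twisting, then $B$ can be chosen inside a line.*

We split off one line at a time. Until the final proof, we fix the following data:

- a gallery $\mathcal H$ in $\mathbb R^p$ of dimension $t\geq 0$;
- a compact set $F\in\mathcal H$ of box dimension $t$;
- a locally spanning set $L$ of covectors on $\mathbb R^p$.

### 4.1. Entropy lemmas

Let $X$ be uniformly distributed on a maximal $2^{-n}$-separated subset of $F$. Let $q$ be independent of $X$ and uniform on $\{0,\dots,n-1\}$, and put $Y=2^qX$. The dependence on $n$ is suppressed. All limits in $n$ are taken along a fixed non-principal ultrafilter.

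Let $\mathcal A$ and $\mathcal B$ be partitions of $\mathbb R^p$ such that each atom of $\mathcal B$ meets boundedly many atoms of $\mathcal A$. Put
$$h(\mathcal A\mid\mathcal B)=\lim_nH\bigl(\mathcal A(Y)\mid\mathcal B(Y),q\bigr).$$
This quantity obeys the usual rules for conditional entropy. It is unchanged if both partitions are dilated by $2$, because this only shifts the range of $q$ by one.

For a linear map $T$, let $\mathcal D_i(T)$ be the partition according to the value of $\lfloor2^iTy\rfloor$, and write $\mathcal D_i=\mathcal D_i(\mathrm{Id})$. For a covector $\ell\ne0$ and $J\geq0$, put
$$e_J(\ell,m)=h\bigl(\mathcal D_m(\ell)\mid\mathcal D_0(\ell)\vee\mathcal D_{-J}\bigr).$$
This is the entropy of the projection inside a slab of width about $1$ and length $2^J$.

**Lemma 4.2.**

1. *If $T$ is invertible, then $h(\mathcal D_m(T)\mid\mathcal D_0(T))=mt$.*
2. *There is $\alpha(\ell)\in[0,1]$ such that, for every $m$, $e_J(\ell,m)$ increases to $m\alpha(\ell)$ as $J\to\infty$.*
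3. *If the atoms of $\mathcal B$ have uniformly bounded diameters and $\ell$ varies by $O(1)$ on each, then $h(\mathcal D_m(\ell)\mid\mathcal B)\le m\alpha(\ell)+O(1)$.*

*Proof.* (1) Put $H_i=H(\lfloor2^iTX\rfloor)$. The conditional entropy is $n^{-1}\sum_{i<n}(H_{i+m}-H_i)$. This sum telescopes. We have $H_i=nt+o(n)$ for $n\le i<n+m$, while $H_i$ is bounded for $i<m$.

(2) Monotonicity in $J$ is clear. Let $\alpha(\ell)=\lim_Je_J(\ell,1)$. The chain rule and dilation invariance give $e_J(\ell,m)=\sum_{i<m}e_{J+i}(\ell,1)$.

(3) For large $J$, each atom of $\mathcal B$ meets $O(1)$ atoms of $\mathcal D_0(\ell)\vee\mathcal D_{-J}$. So the entropy in question is at most $e_J(\ell,m)+O(1)$. ∎

We will use the following elementary observation.

$(*)$ A distribution on $2^m$ points with entropy greater than $m-2^{-m}$ charges every point, since $\log(2^m-1)\le m-2^{-m}$.

The one deep input is Hochman's inverse theorem. A *component* of level $i$ of a measure on $[0,1)$ is its normalised restriction to a dyadic interval of level $i$. Its *$m$-entropy* is its entropy with respect to $\mathcal D_{i+m}$.

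**Theorem 4.3** ([Ho, Theorem 2.7]). *For all $\varepsilon>0$ and $m\in\mathbb N$ there is $\delta>0$ such that the following holds for all large $N$. Let $\mu,\nu$ be probability measures on $[0,1)$ with*
$$H(\mu*\nu,\mathcal D_N)<H(\mu,\mathcal D_N)+\delta N .$$
*Then there are disjoint sets $I_\mu,I_\nu\subset\{1,\dots,N\}$ with $\#I_\mu+\#I_\nu>(1-\varepsilon)N$ such that:*

- *for $i\in I_\mu$, the level $i$ components of $\mu$ with $m$-entropy greater than $(1-\varepsilon)m$ carry mass greater than $1-\varepsilon$;*
- *for $i\in I_\nu$, the level $i$ components of $\nu$ with $m$-entropy less than $\varepsilon m$ carry mass greater than $1-\varepsilon$.*

**Corollary 4.4.** *For all $\beta\in(0,1]$ and $m\in\mathbb N$ there is $\delta>0$ such that the following holds for all large $N$. Let $\mu,\nu$ be probability measures on $2^{-N}\mathbb Z\cap[0,1)$ with*
$$H(\nu)\ge\beta N/2,\qquad H(\mu*\nu)<H(\mu)+\delta N .$$
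*Choose $y$ according to $\mu$, and independently choose $i$ uniformly from $\{1,\dots,N\}$. Then, with probability at least $\beta/8$, $\mu$ charges every level $i+m$ subinterval of the level $i$ interval containing $y$. This event forces $i+m\le N$.*

*Proof.* Apply Theorem 4.3 with $\varepsilon=\min\{\beta/20,\,2^{-m}/m\}$. Summing the average $m$-entropy of the components of $\nu$ over $1\le i\le N$ gives at least $mH(\nu)-m^2$, by telescoping. Each term is at most $m$, and the terms with $i\in I_\nu$ are at most $2\varepsilon m$. Hence
$$\beta N/2-m\le3\varepsilon N+\#I_\mu ,$$
so $\#I_\mu\ge\beta N/4$ for large $N$. For $i\in I_\mu$, apply $(*)$. ∎

### 4.2. Intervals in projections

Let $x\in F$, and let $I$ be the dyadic interval of level $q$ containing $\ell(x)$. Say that $x$ is *$(\ell,m,J)$-full at level $q$* if $\ell(F\cap B(x,2^{J-q}))$ meets all $2^m$ subintervals of $I$ of level $q+m$. Balls are closed. Put
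$$P(\ell,m,J)=\lim_n\mathbb P\bigl(X\text{ is }(\ell,m,J)\text{-full at level }q\bigr),\qquad\alpha^*=\sup_{\ell\in L}\alpha(\ell).$$

**Proposition 4.5.** *Suppose that $\alpha^*=1$ or $\alpha^*<t$. Then there is $\kappa>0$ such that for every $m$ there are $\ell\in L$ and $J$ with $P(\ell,m,J)\ge\kappa$.*

It is essential that $\kappa$ does not depend on $m$.

Here is the idea in the case $\alpha^*<t$. A long thin slab transverse to a nearly optimal projection $\ell$ contains a large slice. Near each point of this slice lies a piece of $F$, and these pieces have almost the same projection. Tilting $\ell$ slightly translates their projections relative to one another, which produces a convolution. The entropy cannot grow, because $\ell$ was nearly optimal. The inverse theorem then forces the projection to fill intervals.

*Proof.* Suppose first that $\alpha^*=1$. Choose $\ell\in L$ and $J$ with $e_J(\ell,m)>m-2^{-m-1}$. By Markov's inequality and $(*)$, with probability at least $1/2$ the conditional law of $\lfloor2^m\ell(Y)\rfloor$ takes all $2^m$ possible values. Thus $P(\ell,m,J+p)\ge1/2$.

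Now suppose that $\alpha^*<t$. Then $p\ge2$, since for $p=1$ parts (1) and (3) of Lemma 4.2 give $\alpha(\ell)\ge t$. Put $\beta=(t-\alpha^*)/p$. Fix $m$, and let $\delta$ be given by Corollary 4.4. Let $N$ be large in terms of $\beta,\delta,m$, and let $\zeta\in(0,1)$ be small in terms of $N$.

*Choosing the slabs.* Choose $\ell\in L$, and then $J$, such that
$$\alpha(\ell)>\alpha^*-1/N,\qquad e_J(\ell,N)>N\alpha(\ell)-\zeta .$$
As $L$ is locally spanning, there are covectors $w_1,\dots,w_{p-1}$ with the following properties:

- $\ell+w_i\in L$ for each $i$;
- the map $S=(w_1,\dots,w_{p-1})$ has norm at most $2^{-J-N}$;
- the map $T=(\ell,S)$ is invertible.

Let $\hat y=2^J\lfloor2^{-J}y\rfloor$ be the corner of the atom of $\mathcal D_{-J}$ containing $y$. Then
$$|Sy-S\hat y|=O(2^{-N}).\tag{4.1}$$
Let $\mathcal S$ be the partition according to $\lfloor S\hat y\rfloor$. Choose $J'\ge J$ so large that all atoms of $\mathcal D_0(T)$ and of $\mathcal D_0(\ell)\vee\mathcal S$ have diameter at most $2^{J'}$. Define
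$$\mathcal C=\mathcal D_0(\ell)\vee\mathcal S\vee\mathcal D_{-J'},\qquad a=\lfloor2^N\ell(y)\rfloor,\qquad b=(b_1,\dots,b_{p-1})=\lfloor2^NS\hat y\rfloor .$$
We identify these functions with the partitions they generate. On an atom of $\mathcal C$, each of $a,b_1,\dots,b_{p-1}$ takes values among $2^N$ consecutive integers.

*Aligning the copies.* The partition $\mathcal C\vee b$ is coarser than $\mathcal D_0(\ell)\vee\mathcal D_{-J}$, while $\mathcal C$ is finer than $\mathcal D_0(\ell)\vee\mathcal D_{-J'}$. By Lemma 4.2(2),
$$N\alpha(\ell)-\zeta<h(a\mid\mathcal C\vee b)\le h(a\mid\mathcal C)\le N\alpha(\ell).\tag{4.2}$$
So, given $\mathcal C$, the mutual information between $a$ and $b$ is less than $\zeta$.

*The slice is large.* By (4.1) and the choice of $J'$, each atom of $\mathcal D_0(T)$ meets $O(1)$ atoms of $\mathcal C$. Also, $(a,b)$ determines the atom of $\mathcal D_N(T)$ up to $O(1)$ choices. Lemma 4.2(1) therefore gives
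$$h(a\vee b\mid\mathcal C)\ge Nt-O(1).$$
Together with (4.2), this yields $h(b\mid\mathcal C)\ge N(t-\alpha^*)-O(1)$. Since $b$ has $p-1$ coordinates and $N$ is large, there is an index $i_0$ with
$$h(b_{i_0}\mid\mathcal C)>\beta N.\tag{4.3}$$

*Tilting the projection.* Put $\ell'=\ell+w_{i_0}\in L$. By (4.1), $a+b_{i_0}=2^N\ell'(y)+O(1)$, and $\ell'$ varies by $O(1)$ on each atom of $\mathcal C$. Lemma 4.2(3) and (4.2) give
$$h(a+b_{i_0}\mid\mathcal C)\le N\alpha^*+O(1)\le h(a\mid\mathcal C)+O(1).\tag{4.4}$$

Let $\mu$ and $\nu$ be the conditional laws of $2^{-N}a(Y)$ and $2^{-N}b_{i_0}(Y)$ given $(q,\mathcal C(Y))$, reduced modulo $1$. They are random measures on $2^{-N}\mathbb Z\cap[0,1)$. The estimates below hold for all $n$ in some member of the ultrafilter.

By (4.2) and Pinsker's inequality, the joint conditional law is on average within $O(\sqrt\zeta)$ of $\mu\times\nu$ in total variation. Entropy is uniformly continuous on measures supported on $2^{N+1}$ points. So, if $\zeta$ is small enough in terms of $N$, then (4.4) implies
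$$\mathbb E\bigl[H(\mu*\nu)-H(\mu)\bigr]=O(1).$$
The quantity in brackets is non-negative. For large $N$, it is therefore less than $\delta N$ outside an event of probability $\beta/4$.

By (4.3) and the bound $H(\nu)\le N$, we have $H(\nu)\ge\beta N/2$ with probability at least $\beta/2$. Hence Corollary 4.4 applies to $(\mu,\nu)$ with probability at least $\beta/4$.

An atom of $\mathcal C$ has diameter at most $2^{J'}$. Thus, if $i$ is uniform on $\{1,\dots,N\}$, then with probability at least $\beta^2/32$ the point $X$ is $(\ell,m,J'+N)$-full at level $q+i$. The laws of $q+i$ and $q$ differ by at most $N/n$ in total variation. We conclude that $P(\ell,m,J'+N)\ge\beta^2/32$. ∎

### 4.3. Product structure of weak tangents

**Proposition 4.6.** *Suppose that, for each $\ell\in L$, the map $y\mapsto(\ell(y),0,\dots,0)$ is a limit of invertible linear maps $g$ with $gF\in\mathcal H$.*

1. *If $t\ge1$, then $\dim\mathcal H'=t-1$.*
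2. *If $t<1$, then $\mathcal H$ contains a compact subset of a line with Hausdorff dimension $t$.*

*Proof.* (1) Since $\alpha^*\le1\le t$, Proposition 4.5 applies. Given $m$, take $\ell\in L$ and $J$ with $P(\ell,m,J)\ge\kappa$. Choose an invertible $g$ with $gF\in\mathcal H$ and
$$\|g-(\ell,0,\dots,0)\|\le2^{-J-m}.\tag{4.5}$$
Let $G$ be the event that $X$ is $(\ell,m,J)$-full at level $q$.

*Finding a large window.* By Lemma 4.2(1), for suitable $n$ we have $\mathbb P(G)\ge\kappa/2$ and
$$H\bigl(\lfloor2^mgY\rfloor\bigm|\lfloor gY\rfloor,\,q,\,\mathbf 1_G\bigr)\ge mt-2 .$$
Since $2^qgF\in\mathcal H$, each conditional law here has entropy at most $\log M_m$, where $M_m=M_m(\mathcal H)$. The average deficit from this bound is at most $\log M_m-mt+2$. So some conditional law on the event $G$ has entropy at least
$$\log M_m-\frac2\kappa\bigl(\log M_m-mt+2\bigr)=m(t-o(1))\qquad\text{as }m\to\infty .$$
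Here we used that $\kappa$ is independent of $m$.

We have found a level $q$ and a unit cube $Q$ with the following property. The points $2^qgx\in Q$, for which $x$ is full at level $q$, meet at least $2^{m(t-o(1))}$ cubes of level $m$. Put $E_m=2^qgF$, and translate so that $Q=[0,1)^p$.

*Attaching and aligning segments.* Let $x$ be one of these full points. For $x'\in B(x,2^{J-q})$, (4.5) gives
$$\bigl|2^qg(x'-x)-(2^q\ell(x'-x),0,\dots,0)\bigr|\le2^{-m}.$$
By fullness, $2^qgx$ therefore lies on a unit segment, parallel to the first axis, all of whose points are within $2^{1-m}$ of $E_m$.

The first coordinates of this segment cover one of the four intervals $[i/2,(i+1)/2]$ with $-1\le i\le2$. By pigeonholing, one interval $I_m$ serves for a subset of our points which still meets $2^{m(t-o(1))}$ cubes of level $m$. Let $B_m$ be the projection of this subset to the last $p-1$ coordinates. It meets at least $2^{m(t-1-o(1))}$ cubes of level $m$, and $I_m\times B_m$ is within $2^{1-m}$ of $E_m$.

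Lemma 2.2 now gives $\dim\mathcal H'\ge t-1$. The reverse inequality always holds.

(2) Let $\mathcal L=\{B\subset\mathbb R:B\times\{0\}\in\mathcal H\}$. This is a gallery of dimension at most $t$, and it contains $\ell(F)$ for every $\ell\in L$. Hence $e_J(\ell,m)\le\log M_m(\mathcal L)$, and so $\alpha^*\le\dim\mathcal L$.

If $\alpha^*<t$, then Proposition 4.5 provides full points for every $m$. This gives $M_m(\mathcal L)=2^m$ for all $m$, contradicting $t<1$. So $\dim\mathcal L=t$, and Lemma 2.1 completes the proof. ∎

*Proof of Theorem 4.1.* We show by induction that $\dim\mathcal H_j=s-j$ for $0\le j\le k$. The case $j=0$ is (2.1).

Suppose that $\dim\mathcal H_j=s-j$ and that $\Gamma$ is $j$-twisting. Let $F\in\mathcal H_j$ be given by Lemma 2.1, and choose $(x,O)$ such that $O(\mathbb R^j\times F)$ occurs at $x$. Put $W=O(\mathbb R^j\times\{0\})$, and use $O$ to identify $W^\perp$ with $\mathbb R^{d-j}$.

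For $f\in\Gamma$, let $g_f$ be the restriction of $Df(x)$ to $W^\perp$, followed by the orthogonal projection onto $(Df(x)W)^\perp$ and an isometry onto $\mathbb R^{d-j}$. By (2.2), we have $g_fF\in\mathcal H_j$. Also $|g_fy|=|y|_f$.

Let $L$ be a locally spanning set of limit covectors of these norms. For $\ell\in L$, some sequence of multiples of the maps $g_f$ converges to $\ell(\cdot)u$, where $u$ is a unit vector. Since $\mathcal H_j$ is invariant under similarities, we may take $u$ to be the first basis vector. So the hypothesis of Proposition 4.6 holds for $\mathcal H_j$.

If $j<k$, then $s-j\ge1$, and part (1) with (2.1) gives $\dim\mathcal H_{j+1}=s-j-1$. This completes the induction. Applying Lemma 2.1 to $\mathcal H_k$ proves the first assertion. The second follows from part (2), with $j=k$. ∎

## 5. Consequences

### 5.1. Completing the proof of the splitting results

*Proof of Theorem A.* For $1\le i\le d$, the representation $\wedge^i\mathbb R^{d+1}$ of the Zariski connected group $\mathrm{SL}_{d+1}(\mathbb R)$ is irreducible and proximal. By Zariski density, $\wedge^i\Gamma$ is strongly irreducible. By the theorem of Gol'dsheid and Margulis [GM] (see also [BQ, Chapter 6]), it is proximal.

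Proposition 3.3(2) shows that $\Gamma$ is $j$-twisting for all $0\le j<d$. Apply Theorem 4.1 to the preimage of $K$ in the sphere. If $s=d$, take $B$ to be a point. ∎

The splitting assertion in Theorem C(2) follows in the same way from Proposition 3.3(1).

### 5.2. Conformal and Nagata dimensions

*Proof of (1.1).* This argument is as in [AR, §5.3], and only needs $\Gamma$ to be $0$-twisting. It therefore covers Corollary B, Theorem C(1) and remark 2 of §1.2.

If $s<1$, then $\mathcal C\dim_{\mathrm A}K=0$ by [MT, Corollary 5.1.11]. If $s\ge1$, then Theorem 4.1 with $k=1$ gives a weak tangent containing $[0,1]\times B$, where $B$ is compact and $\dim_{\mathrm H}B=s-1$.

Passing to a weak tangent does not increase conformal Assouad dimension [MT, Proposition 6.1.5]. Every quasisymmetric image of $[0,1]\times B$ has Hausdorff dimension at least $1+\dim_{\mathrm H}B$ [MT, Proposition 4.1.11]. Hence $\mathcal C\dim_{\mathrm A}K\ge s$. ∎

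*Proof that $\dim_{\mathrm N}K=\lfloor s\rfloor$.* Le Donne and Rajala [LR, Theorem 1.1] proved that $\dim_{\mathrm N}\le\dim_{\mathrm A}$ for all metric spaces. This gives the upper bound.

Conversely, let $n=\dim_{\mathrm N}K$, with constant $c$, and let $k=\lfloor s\rfloor$. Since $\mathbb R^k$ lies in a weak tangent, some magnification of $K$ passes within distance $1/4$ of every point of a $k$-dimensional cube of side $c+2$.

Take a cover of this magnified set as in the definition, with $r=1$. The open $1/3$-neighbourhoods of its members cover the cube with multiplicity at most $n+1$, and none of them meets two opposite faces. Lebesgue's covering theorem gives $n\ge k$. ∎

### 5.3. Projections

It remains to prove the last assertion of Theorem C. Let $\rho=\operatorname{rank}\pi\ge1$, and let $\mathbb R^k\times B$ be the set given by the splitting assertion.

If $\rho\le k$, let $E$ be a $\rho$-dimensional subspace of $\mathbb R^k$. Otherwise, let $E=\mathbb R^k\times B$. In both cases $\dim_{\mathrm H}E=\min\{\rho,s\}$, and $E$ occurs in $K$ inside a subspace $U$ of some dimension $r$ with $1\le r\le\rho$.

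The map $\wedge^r\pi$ is non-zero and $\wedge^r\Sigma$ is irreducible. So there is $A\in\Sigma$ such that $\pi A$ is injective on $U$. By (2.2), the set $AE$ occurs in $K$, and hence $\pi AE$ occurs in $\pi(K)$. Proposition 1.1 gives
$$\dim_{\mathrm A}\pi(K)\ge\dim_{\mathrm H}\pi AE=\min\{\rho,s\}.\qquad∎$$

## References

[AR] R. Anttila and A. Rutar, *Fibre stability for dominated self-affine sets*, arXiv preprint, December 2024.

[BHR] B. Bárány, M. Hochman and A. Rapaport, *Hausdorff dimension of planar self-affine sets and measures*, Invent. Math. 216 (2019).

[BKK] B. Bárány, A. Käenmäki and I. Kolossváry, *Projections of self-affine sets onto lines*, arXiv:2607.14740.

[BKR] B. Bárány, A. Käenmäki and E. Rossi, *Assouad dimension of planar self-affine sets*, Trans. Amer. Math. Soc. 374 (2021).

[BQ] Y. Benoist and J.-F. Quint, *Random walks on reductive groups*, Springer, 2016.

[FH] J. M. Fraser and D. C. Howroyd, *Assouad type dimensions for self-affine sponges*, Ann. Acad. Sci. Fenn. Math. 42 (2017).

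[Fu] H. Furstenberg, *Ergodic fractal measures and dimension conservation*, Ergodic Theory Dynam. Systems 28 (2008).

[GM] I. Ya. Gol'dsheid and G. A. Margulis, *Lyapunov indices of a product of random matrices*, Russian Math. Surveys 44 (1989).

[GMT] O. Glorieux, D. Monclair and N. Tholozan, *Hausdorff dimension of limit sets for projective Anosov representations*, J. Éc. polytech. Math. 10 (2023).

[Ho] M. Hochman, *On self-similar sets with overlaps and inverse theorems for entropy*, Ann. of Math. 180 (2014).

[HS] M. Hochman and P. Shmerkin, *Local entropy averages and projections of fractal measures*, Ann. of Math. 175 (2012).

[KOR] A. Käenmäki, T. Ojala and E. Rossi, *Rigidity of quasisymmetric mappings on self-affine carpets*, Int. Math. Res. Not. (2018).

[LPX] J. Li, W. Pan and D. Xu, *On the dimension of limit sets on $\mathbb P(\mathbb R^3)$ via stationary measures: the theory and applications*, arXiv preprint, 2023.

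[LPZ] J. Li, W. Pan and Z. Zhang, *Dimension of affine iterated function systems on $\mathbb R^d$*, arXiv:2610.15485.

[LR] E. Le Donne and T. Rajala, *Assouad dimension, Nagata dimension, and uniformly close metric tangents*, Indiana Univ. Math. J. 64 (2015).

[Ma] J. M. Mackay, *Assouad dimension of self-affine carpets*, Conform. Geom. Dyn. 15 (2011).

[MT] J. M. Mackay and J. T. Tyson, *Conformal dimension: theory and application*, Amer. Math. Soc., 2010.

[Or] T. Orponen, *On the Assouad dimension of projections*, Proc. London Math. Soc. 122 (2021).

[Pa] P. Pansu, *Dimension conforme et sphère à l'infini des variétés à courbure négative*, Ann. Acad. Sci. Fenn. Ser. A I Math. 14 (1989).

[PSW] M. B. Pozzetti, A. Sambarino and A. Wienhard, *Conformality for a robust class of non-conformal attractors*, J. Reine Angew. Math. 774 (2021).

[Wu] M. Wu, *Projection theorems with countably many exceptions and applications to the exact overlaps conjecture*, arXiv:2503.21923.
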